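\documentclass[12pt,leqno,fleqn]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[fleqn]{mathtools}
\usepackage{amssymb,mathrsfs}
\usepackage[top=1.5in, bottom=1.5in, left=1.25in, right=1.25in]{geometry}
\usepackage{tikz}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\ave}[1]{\left\langle #1 \right\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Sharp Improving Properties for Discrete Spherical Maximal Means]{Sharp $\ell^p(\Z^d)$-Improving Properties and Sparse Bounds for Discrete Spherical Maximal Means}
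\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For each $d\geq 5$ we determine the exact range of $\ell^p(\Z^d)$-improving estimates and sparse bounds for discrete spherical maximal means, endpoints included. The range is strictly larger than the polygon of Kesler, Lacey, and Mena. As a consequence, the discrete spherical maximal operator is of weak type at $p=\frac{d}{d-2}$. The proof combines Strichartz estimates on the torus with incidence bounds for lattice spheres.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper characterizes the exponents for which discrete spherical maximal means obey $\ell^p$-improving estimates and sparse bounds in dimensions $d\geq5$. We show that the necessary conditions found by Kesler in \cite{Kesler1} are sufficient, even when they hold with equality. This settles the region left open in \cite{Kesler2} and \cite{KLM}. We first review the continuous theory and fix notation.

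Write $\mathbf{A}_\lambda f(x)=\int_{S^{d-1}}f(x-\lambda y)\,d\sigma(y)$ for the mean of $f$ over a sphere of radius $\lambda$ in $\R^d$. For $d\geq 3$, Stein \cite{Stein} shows that $\sup_\lambda|\mathbf{A}_\lambda|$ is bounded on $L^p(\R^d)$ when $p>\frac d{d-1}$. The improving properties are due to Schlag \cite{Schlag} in the plane and to Schlag and Sogge \cite{SS} in higher dimensions.

\begin{theorem}\label{Thm:Cont}
Let $d\geq3$, and let $\mathcal{T}(d)$ be the interior of the convex hull of
\begin{align*}
T_{d,1}&=(0,1), & T_{d,2}&=\left(\tfrac{d-1}d,\tfrac1d\right),\\
T_{d,3}&=\left(\tfrac{d-1}d,\tfrac{d-1}d\right), & T_{d,4}&=\left(\tfrac{d^2-d}{d^2+1},\tfrac{d^2-d+2}{d^2+1}\right).
\end{align*}
If $(\frac1p,\frac1r)\in\mathcal{T}(d)$, then $\sup_{1\leq\lambda<2}|\mathbf{A}_\lambda|$ maps $L^p(\R^d)$ to $L^{r'}(\R^d)$.
\end{theorem}

Lacey \cite{Lacey} proves sparse bounds for $\sup_{\lambda>0}|\mathbf{A}_\lambda|$ in the same region. We need this notion only on $\Z^d$. A \emph{cube} $Q$ is a product of $d$ intervals, each consisting of $\ell(Q)$ consecutive integers. We write $\E_Q$ for the mean over $Q$ and put $\ave{f}_{Q,t}=(\E_Q|f|^t)^{1/t}$. A collection $\cS$ of cubes is \emph{sparse} if there are pairwise disjoint sets $E_Q\subset Q$, $Q\in\cS$, with $|E_Q|>\frac12|Q|$. Set
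\[
\Lambda_{\cS,p,r}(f,g)=\sum_{Q\in\cS}\ave{f}_{Q,p}\ave{g}_{Q,r}|Q|.
\]
The sparse norm $\|T:(p,r)\|$ is the least $C$ such that
\[
|\langle Tf,g\rangle|\leq C\sup_{\cS\text{ sparse}}\Lambda_{\cS,p,r}(f,g)
\]
for all finitely supported $f,g$. When $\frac1p+\frac1r\leq1$ the supremum is infinite for all nonzero $f,g$, so we consider sparse bounds only for $\frac1p+\frac1r>1$.

For $\lambda\in\tilde\Lambda:=\{\lambda>0:\lambda^2\in\Z\}$, the discrete spherical mean is
\[
\sA_\lambda f(x)=\frac{1}{|\{y\in\Z^d:|y|=\lambda\}|}\sum_{y\in\Z^d:\,|y|=\lambda}f(x-y).
\]
All suprema in $\lambda$ are taken over $\tilde\Lambda$ from now on, and $2^\N=\{1,2,4,\dots\}$. The first assertion below is due to Magyar, Stein, and Wainger \cite{MSW}, and the second to Ionescu \cite{Ionescu}.

\begin{theorem}\label{Thm:MSW}
Let $d\geq5$. The operator $\sup_\lambda|\sA_\lambda|$ is bounded on $\ell^p(\Z^d)$ for $p>\frac d{d-2}$, and it is of restricted weak type at $p=\frac d{d-2}$.
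\end{theorem}

Kesler \cite{Kesler1} obtains improving estimates and sparse bounds in the open triangle with vertices $(0,1)$, $(\frac{d-2}d,\frac2d)$, $(\frac{d-2}d,\frac{d-2}d)$. In \cite{Kesler2} he enlarges this triangle, for $d\geq6$, to a quadrilateral $\mathcal{R}_*(d)$. The best previous result known to us is the following theorem of Kesler, Lacey, and Mena \cite{KLM}, whose region contains $\mathcal{R}_*(d)$.

\begin{theorem}\label{Thm:KLM}
Let $d\geq5$, and let $\mathcal{Z}(d)$ be the interior of the convex hull of $(0,1)$ and the points
\[
\tfrac{d-4}{d-2}\,T_{d,j}+\tfrac2{d-2}\left(\tfrac12,\tfrac12\right),\qquad j=2,3,4.
\]
Then $\|\sup_\lambda|\sA_\lambda|:(p,r)\|<\infty$ for $(\frac1p,\frac1r)\in\mathcal{Z}(d)$. At $(\frac{d-2}d,\frac{d-2}d)$ the sparse bound holds for indicator functions.
\end{theorem}

The authors of \cite{KLM} describe this range as conjecturally sharp. We show that it is not. Let $\cP(d)$ be the \emph{closed} triangle with vertices
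\[
P_{d,1}=(0,1),\qquad P_{d,2}=\left(\tfrac{d-2}d,\tfrac2d\right),\qquad P_{d,3}=\left(\tfrac{d-2}d,\tfrac{d^2-2d+4}{d^2}\right).
\]
Equivalently, $(\frac1p,\frac1r)\in[0,1]^2$ lies in $\cP(d)$ when $\frac1p+\frac1r\geq1$ and
\begin{equation}\label{Def:P}
\frac1p+\frac2d\leq1,\qquad \frac1r+\frac2{dp}\leq1 .
\end{equation}
For every $d\geq5$, this triangle strictly contains the closure of $\mathcal{Z}(d)$; see Figure \ref{Fig}.

\begin{figure}
\begin{tikzpicture}[scale=5]
\draw[thick,->] (-.1,0) -- (1.15,0) node[below] {$\frac1p$};
\draw[thick,->] (0,-.1) -- (0,1.15) node[left] {$\frac1r$};
\draw[fill=blue!45] (0,1) -- (.667,.333) -- (.667,.778) -- cycle;
\draw[fill=green!45] (0,1) -- (.667,.333) -- (.667,.667) -- (.655,.682) -- cycle;
\draw[loosely dashed] (0,1) -- (1,1) node[above] {$(1,1)$} -- (1,0);
\draw (.667,.02) -- (.667,-.02) node[below] {$\frac{d-2}{d}$};
\draw (.02,.667) -- (-.02,.667) node[left] {$\frac{d-2}{d}$};
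\draw (.02,.333) -- (-.02,.333) node[left] {$\frac{2}{d}$};
\fill (0,1) circle (.01) node[left] {$P_{d,1}$};
\fill (.667,.333) circle (.01) node[right] {$P_{d,2}$};
\fill (.667,.778) circle (.01) node[right] {$P_{d,3}$};
\draw (.54,.62) node {$\mathcal{Z}(d)$};
\end{tikzpicture}
\caption{The triangle $\cP(d)$, drawn for $d=6$. The green part is the region $\mathcal{Z}(d)$ of Theorem \ref{Thm:KLM}. Theorem \ref{Thm:Main} adds the blue part and the boundary.}
\label{Fig}
\end{figure}

Our main result is as follows.

\begin{theorem}\label{Thm:Main}
Let $d\geq5$ and $1\leq p,r\leq\infty$. There is $A=A(d,p,r)$ such that
\begin{equation}\label{Est:Imp}
\Big\|\sup_{\Lambda\leq\lambda<2\Lambda}|\sA_\lambda|\Big\|_{\ell^p\to\ell^{r'}}\leq A\,\Lambda^{d(1/r'-1/p)}\qquad\forall\Lambda\in2^\N
\end{equation}
if and only if $(\frac1p,\frac1r)\in\cP(d)$. When $\frac1p+\frac1r>1$, the sparse bound
\begin{equation}\label{Est:Sp}
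\Big\|\sup_{\lambda\in\tilde\Lambda}|\sA_\lambda|:(p,r)\Big\|<\infty
\end{equation}
holds if and only if $(\frac1p,\frac1r)\in\cP(d)$.
\end{theorem}

Two consequences follow. Corollary \ref{Cor:Norm} gives the order of the norm in \eqref{Est:Imp} for all $p\leq r'$. Corollary \ref{Cor:Weak} upgrades Ionescu's estimate to weak type $(\frac d{d-2},\frac d{d-2})$.

The proof does not use Theorems \ref{Thm:Cont}--\ref{Thm:KLM}. Its one deep ingredient is the Strichartz estimate on $\T^d$ (Theorem \ref{Thm:Str}). In \S2 we split the spherical means into a main term and residual terms. The main term is estimated in \S3 by moments of Ramanujan sums, following \cite{Kesler2,KLM}. Earlier work bounds the residual terms from $\ell^2$ to $\ell^2$. In \S4 we bound them from $\ell^2$ to $\ell^s$, for $s$ near $\frac{2(d+2)}d$, with essentially the same decay and over all scales at once. This handles radii that are large in terms of the densities of the sets being tested. The remaining radii are handled in \S5 by counting incidences. Apart from two explicit terms, all these estimates gain a power of the densities, and this allows us to reach the endpoints in \S6 and \S7.

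The closest precedent for \S5 concerns a single radius. Han and Yang \cite{HY}, extending \cite{Hughes,KL}, obtain the sharp range of $\ell^p\to\ell^{p'}$ estimates for a fixed $\sA_\lambda$, with a loss $\lambda^\epsilon$. They combine the circle method with a count of points on a common sphere, organized by affine rank. In our setting the radius depends on the center, and we mainly count centers of spheres through a common point.

Throughout, $d\geq5$, $e(t)=e^{2\pi it}$, and $\|t\|$ is the distance from $t$ to $\Z$. Implicit constants may depend on $d$, on the Lebesgue exponents, and on an arbitrarily small $\delta>0$ wherever $\delta$ appears. We use the divisor bound $\nu(n)\lesssim n^\delta$, where $\nu(n)$ is the number of divisors of $n$, and the classical estimate (see \cite{MSW})
\begin{equation}\label{Est:Count}
|\{y\in\Z^d:|y|^2=n\}|\simeq n^{d/2-1}\qquad\forall n\geq1.
\end{equation}

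\section{Decomposing Spherical Means}

We begin by localizing to dyadic cubes. For a cube $Q$ with $\ell(Q)=N$, put
\[
\sM_Qf(x)=1_Q(x)\,N^{2-d}\max_{0\leq n\leq dN^2}\ \sum_{y\in Q:\,|x-y|^2=n}|f(y)|.
\]
By \eqref{Est:Count}, $\sM_Q1\lesssim1$.

For $\omega\in\{0,1\}^d$, let $\mathcal{D}^\omega$ consist of the cubes $m+\{0,\dots,2^k-1\}^d$ with $k\geq0$ and $3m\equiv\omega\pmod{2^k}$. The cubes of a given side length partition $\Z^d$, and these partitions are nested. In one dimension, left endpoints of intervals of length $2^k$ from the two different systems are at least $(2^k-1)/3$ apart. An interval of diameter less than $4\Lambda$ therefore lies in an interval of length $16\Lambda$ from one of the systems. Hence
\begin{equation}\label{Est:Loc}
\sup_{\Lambda\leq\lambda<2\Lambda}|\sA_\lambda f|\lesssim\sum_{\omega}\ \sum_{Q\in\mathcal{D}^\omega:\,\ell(Q)=16\Lambda}\sM_Qf .
\end{equation}
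We fix one system $\mathcal{D}^\omega$ and call its members dyadic. A \emph{tree with top $Q_0$} is a collection $\cG\ni Q_0$ of dyadic subcubes of a dyadic cube $Q_0$, such that every dyadic $Q'$ with $Q\subset Q'\subset Q_0$ for some $Q\in\cG$ belongs to $\cG$.

Next we apply the circle method. Define the height of $t\in\T$ at scale $N$ by
\[
h_N(t)=\min_{q\geq1}\max\{q,N^2\|qt\|\}.
\]
Dirichlet's theorem gives $1\leq h_N(t)\leq N$. Choosing a minimizing $q$, we can write
\begin{equation}\label{Def:Height}
t=\frac aq+\frac\tau{N^2},\qquad a\in\Z_q^\times,\qquad h_N(t)=q\max\{1,|\tau|\}.
\end{equation}
The set $\mathfrak{M}=\{t:h_N(t)\leq H\}$ is the union of the arcs $|t-\frac aq|\leq\frac H{qN^2}$ with $q\leq H$ and $a\in\Z_q^\times$. Thus
\begin{equation}\label{Est:Meas}
|\{t:h_N(t)\leq H\}|\leq2H^2/N^2 .
\end{equation}
If $H\leq N/2$, these arcs are disjoint, because $\frac H{qN^2}+\frac H{q'N^2}\leq\frac1{2qq'}$ for $q,q'\leq H$.

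For $\ell(Q)=N$ and $H\in2^\N$, set $w_{N,H}(m)=\int_{\mathfrak{M}}e(mt)\,dt$ and
\begin{align*}
U_Qf(x,t)&=\E_{y\in Q}\,f(y)\,e(t|x-y|^2),\\
\sC_{Q,H}f(x)&=1_Q(x)\,N^{2-d}\max_{0\leq n\leq dN^2}\sum_{\substack{y\in Q\\|x-y|^2\neq n}}\big|f(y)\,w_{N,H}(|x-y|^2-n)\big|,\\
\sR_{Q,H}f(x)&=1_Q(x)\,N^2\int_{H\leq h_N(t)<2H}|U_Qf(x,t)|\,dt .
\end{align*}
We call $\sC_{Q,H}$ the main term and $\sR_{Q,H}$ the residual term of height $H$. The points of the sphere itself are omitted from the main term. This is a form of the absorption argument of \cite{KLM}; see also \cite{HY}.

\begin{lemma}\label{L:Dec}
If $f\geq0$, $H\in2^\N$, and $\ell(Q)\geq2H$, then
\[
\sM_Qf\leq2\,\sC_{Q,H}f+2\sum_{H'\in2^\N:\,H'\geq H}\sR_{Q,H'}f .
\]
\end{lemma}

\begin{proof}
The integral of $e(mt)$ over $\T\setminus\mathfrak{M}$ is $1-|\mathfrak{M}|$ for $m=0$, and it is $-w_{N,H}(m)$ for integers $m\neq0$. Therefore
\begin{align*}
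(1-|\mathfrak{M}|)\sum_{\substack{y\in Q\\|x-y|^2=n}}f(y)
={}&\sum_{\substack{y\in Q\\|x-y|^2\neq n}}f(y)\,w_{N,H}(|x-y|^2-n)\\
&+N^d\int_{\T\setminus\mathfrak{M}}U_Qf(x,t)\,e(-nt)\,dt .
\end{align*}
Multiply by $N^{2-d}$, and note that $|\mathfrak{M}|\leq\frac12$ by \eqref{Est:Meas}.
\end{proof}

\section{Improving Properties for $\sC_{Q,H}$}

In this section we bound the main term pointwise. Let $c_q(m)=\sum_{a\in\Z_q^\times}e(am/q)$ be the Ramanujan sum, and put
\[
\Gamma_H(m)=\sum_{q\leq H}\frac{|c_q(m)|}q .
\]
The next lemma is a variant of the moment bounds of Bourgain \cite{Bourgain93} and Kesler \cite[Lemma 5]{Kesler2}. Since $m=0$ is excluded, no relation between $M$ and $H$ is required.

\begin{lemma}\label{L:Ram}
For all integers $k,M,H\geq1$ and all $\delta>0$,
\[
\frac1M\sum_{0<|m|\leq M}\Gamma_H(m)^k\lesssim_{k}H^\delta .
\]
\end{lemma}

\begin{proof}
Let $\nu_H(m)$ count the positive divisors of $m$ that are at most $H$. The standard bound $|c_q(m)|\leq(q,m)$ gives $\Gamma_H(m)\leq(1+\log H)\,\nu_H(m)$. Moreover,
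\[
\frac1M\sum_{m=1}^M\nu_H(m)^k\leq\sum_{g_1,\dots,g_k\leq H}\frac1{\operatorname{lcm}(g_1,\dots,g_k)}\leq\sum_{L\leq H^k}\frac{\nu(L)^k}L .
\]
The divisor bound completes the proof.
\end{proof}

\begin{prop}\label{Prop:C}
If $\ell(Q)\geq2H$ and $|E\cap Q|\leq\alpha|Q|$, then for every $\delta>0$
\[
\sC_{Q,H}1_E\lesssim H^{1+\delta}\alpha^{1-\delta}.
\]
\end{prop}

\begin{proof}
Since the arcs of $\mathfrak{M}$ are disjoint,
\[
|w_{N,H}(m)|=\Big|\sum_{q\leq H}c_q(m)\int_{|\theta|\leq H/(qN^2)}e(m\theta)\,d\theta\Big|\leq\frac{2H}{N^2}\,\Gamma_H(m).
\]
Fix $x\in Q$ and $0\leq n\leq dN^2$. For $y\in Q$, the integer $m=|x-y|^2-n$ satisfies $|m|\leq dN^2$. By \eqref{Est:Count}, each value of $m$ occurs for $O(N^{d-2})$ points $y$. H\"older's inequality with an integer $k\geq1/\delta$ gives
\[
\sC_{Q,H}1_E(x)\lesssim H\alpha^{1-1/k}\Big(\frac1{N^2}\sum_{0<|m|\leq dN^2}\Gamma_H(m)^k\Big)^{1/k}.
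\]
We may assume $\alpha\leq1$, and Lemma \ref{L:Ram} applies.
\end{proof}

\section{Improving Properties for $\sR_{Q,H}$}

Throughout this section we fix
\[
\frac{2(d+2)}d<s<\frac{d+2}2,\qquad\gamma=\frac{d+2}s-2\in\Big(0,\frac d2-2\Big).
\]
We aim at the following estimate for the residual terms over a whole tree.

\begin{theorem}\label{Thm:Res}
Let $\cG$ be a tree with top $Q_0$, and suppose that $\ave{f}_{Q,2}\leq1$ for all $Q\in\cG$. Then for all $H\in2^\N$,
\[
\Big\langle\sup_{Q\in\cG}\sR_{Q,H}f\Big\rangle_{Q_0,s}\lesssim H^{-\gamma}\log(2H).
\]
\end{theorem}

We use the scale-invariant Strichartz estimate. It was proved by Bourgain and Demeter \cite{BD} with a loss $N^\epsilon$. The form below is the square torus case of \cite[Theorem 1.1]{KV}.

\begin{theorem}\label{Thm:Str}
Let $s>\frac{2(d+2)}d$ and $Q=\{0,\dots,N-1\}^d$. Then
\[
\Big\|\sum_{y\in Q}f(y)\,e(y\cdot\xi+t|y|^2)\Big\|_{L^s(\T^d\times\T)}\lesssim N^{\frac d2-\frac{d+2}s}\|f\|_{\ell^2(Q)} .
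\]
\end{theorem}

A sampling argument of large sieve type converts this into an estimate on one cube.

\begin{lemma}\label{L:Single}
For every cube $Q$ and $H\in2^\N$, we have $\ave{\sR_{Q,H}f}_{Q,s}\lesssim H^{-\gamma}\ave{f}_{Q,2}$.
\end{lemma}

\begin{proof}
Translate so that $Q=\{0,\dots,N-1\}^d$. Fix $t$ and let $h=h_N(t)$. We claim that for every $\xi\in\T$,
\begin{equation}\label{Est:Spacing}
|\{0\leq k<N:\|2tk-\xi\|\leq1/N\}|\lesssim N/h .
\end{equation}
Write $t$ as in \eqref{Def:Height}. Since $q|\tau|\leq N$, we have $|2k\tau/N^2|\leq2/q$ for $0\leq k<N$. Each $k$ counted in \eqref{Est:Spacing} thus satisfies $\|2ka/q-\xi\|\leq3/q$, so these $k$ lie in $O(1)$ residue classes modulo $q$. Each class contains $O(N/q)$ values of $k$, which proves the claim if $h=q$. Otherwise $h=q|\tau|$. As $k$ runs through one class, $2tk$ then moves around $\T$ in equal steps of length $2h/N^2$ and travels a distance at most $2$. It visits an arc of length $2/N$ at most $O(N/h)$ times, and \eqref{Est:Spacing} follows.

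Put $\Psi_t(\xi)=\sum_{y\in Q}f(y)e(y\cdot\xi+t|y|^2)$, so that
\[
|U_Qf(x,t)|=N^{-d}|\Psi_t(-2tx)| .
\]
Let $W$ be a product of de la Vall\'ee Poussin kernels with $\Psi_t=\Psi_t*W$ and $|W(\xi)|\lesssim N^d\prod_{i}(1+N\|\xi_i\|)^{-2}$. Then $|\Psi_t|^s\lesssim|\Psi_t|^s*|W|$. Applying \eqref{Est:Spacing} in each coordinate gives $\E_{x\in Q}|W(-2tx-\xi)|\lesssim(N/h)^d$ uniformly in $\xi\in\T^d$. Hence
\[
\ave{U_Qf(\cdot,t)}_{Q,s}\lesssim N^{-d}(N/h)^{d/s}\|\Psi_t\|_{L^s(\T^d)} .
\]
Integrate over $\{H\leq h_N<2H\}$. By Minkowski's inequality, H\"older's inequality, \eqref{Est:Meas}, and Theorem \ref{Thm:Str},
\[
\ave{\sR_{Q,H}f}_{Q,s}\lesssim N^{2-d}\Big(\frac NH\Big)^{\frac ds}\Big(\frac HN\Big)^{2-\frac2s}N^{d-\frac{d+2}s}\ave{f}_{Q,2}=H^{-\gamma}\ave{f}_{Q,2}.\qedhere
\]
\end{proof}

To pass from one cube to a tree, we approximate $f$ on each cube by a trigonometric polynomial with rational frequencies and count the jumps of these approximations. The idea comes from Bourgain's multi-frequency maximal inequality \cite{Bourgain89} and L\'epingle's inequality \cite{Lepingle}, but we need neither result.

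\begin{proof}[Proof of Theorem \ref{Thm:Res}]
We may assume that $f$ is supported in $Q_0$. Put
\[
K=(2H)^{2d+5},\qquad\varepsilon=(2H)^{-d-2}.
\]
There are $O(\log2H)$ dyadic side lengths below $K^2$. By Lemma \ref{L:Single}, each of them contributes $O(H^{-\gamma})$. After discarding these cubes, we may assume that $\ell(Q)\geq K^2$ for all $Q\in\cG$.

\emph{Step 1: projections.} Let $\Theta\subset\T^d$ be the set of points $l/q$ with $l\in\Z^d$ and $1\leq q<2H$. Let $V$ be the span of the functions $e(\theta\cdot y)$, $\theta\in\Theta$, with the inner product that makes them orthonormal. Every function on $\Z^d$ that is $q\Z^d$-periodic for some $q<2H$ belongs to $V$. We have $|\Theta|\leq(2H)^{d+1}$, and distinct points of $\Theta$ are at least $(2H)^{-2}$ apart in some coordinate. Summing geometric series, we obtain
\begin{equation}\label{Est:Gram}
|\E_B\,v\bar w-(v,w)_V|\leq\varepsilon\|v\|_V\|w\|_V\qquad\forall v,w\in V
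\end{equation}
for every cube $B$ with $\ell(B)\geq K$. In particular, $\frac12\|v\|_V^2\leq\ave{v}_{B,2}^2\leq2\|v\|_V^2$.

For such $B$, let $v_B\in V$ be the unique element for which $v_B1_B$ is the orthogonal projection of $f1_B$ onto $\{v1_B:v\in V\}$ in $\ell^2(B)$. Then $\|v_Q\|_V\leq\sqrt2$ for $Q\in\cG$. For dyadic $L$ with $K\leq L\leq\ell(Q_0)$, put
\[
f_L=\sum_{B\subset Q_0\text{ dyadic},\ \ell(B)=L}v_B1_B .
\]
The $f_L$ are orthogonal projections of $f$ onto nested subspaces, so the differences $f_L-f_{2L}$ are mutually orthogonal. On a cube $Q\in\cG$ of side $N$ we split
\begin{equation}\label{Est:Split}
f=(f-f_{N/K})+(f_{N/K}-f_N)+v_Q .
\end{equation}
The first two pieces have $\ave{\cdot}_{Q,2}\leq2$.

\emph{Step 2: the first two pieces.} Let $x\in Q$ and $t=\frac aq+\frac\tau{N^2}$, with $q<2H$ and $|\tau|<2H$. Then
\[
e(t|x-y|^2)=\chi_{a/q,x}(y)\,e(\tau|x-y|^2/N^2),\qquad\chi_{a/q,x}(y):=e(a|x-y|^2/q).
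\]
The function $\overline{\chi_{a/q,x}}$ is a unit vector of $V$. The second factor varies by $O(H/K)=O(\varepsilon)$ on each dyadic $B\subset Q$ of side $N/K$. Let $y_B$ be the corner of $B$ with least coordinates. For any function $\phi$ on $Q$, it follows that
\begin{equation}\label{Est:Freeze}
U_Q\phi(x,t)=K^{-d}\sum_Be(\tau|x-y_B|^2/N^2)\,\E_B(\phi\,\chi_{a/q,x})+O(\varepsilon\ave{\phi}_{Q,1}).
\end{equation}
For $\phi=f-f_{N/K}$, all the means $\E_B(\phi\chi_{a/q,x})$ vanish. By \eqref{Est:Meas},
\[
\sR_{Q,H}(f-f_{N/K})\lesssim H^2\varepsilon\leq H^{-d}.
\]
For the second piece we use Lemma \ref{L:Single}, the inequality $s>2$, and orthogonality:
\begin{align*}
\sum_{Q\in\cG}\big\|\sR_{Q,H}(f_{\ell(Q)/K}-f_{\ell(Q)})\big\|_s^s
&\lesssim H^{-\gamma s}\sum_{Q\in\cG}|Q|\ave{f_{\ell(Q)/K}-f_{\ell(Q)}}_{Q,2}^2\\
&\leq H^{-\gamma s}\sum_N\|f_{N/K}-f_N\|_2^2\\
&\leq H^{-\gamma s}(\log_2K)\,|Q_0| .
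\end{align*}
Both contributions are acceptable.

\emph{Step 3: a majorant independent of the scale.} For $v\in V$, put
\[
G_{a/q}v(x)=(v,\overline{\chi_{a/q,x}})_V,\qquad Sv=\sum_{q<2H}\Big(\frac qH\Big)^{\frac d2-1}\sum_{a\in\Z_q^\times}|G_{a/q}v| .
\]
The operator $S$ is subadditive. We claim that for all $Q\in\cG$ and $v\in V$,
\begin{align}
\sR_{Q,H}v&\lesssim1_Q\,(Sv+H^{-d}\|v\|_V),\label{Est:S1}\\
\ave{Sv}_{Q,s}&\lesssim H^{-\gamma}\|v\|_V .\label{Est:S2}
\end{align}
Take $\phi=v$ in \eqref{Est:Freeze}. Apply \eqref{Est:Gram} on each $B$, which is allowed since $N/K\geq K$, and replace the resulting Riemann sum by an integral. With $z_x=(x-y_Q)/N\in[0,1]^d$, this gives
\begin{align}
U_Qv(x,t)&=G_{a/q}v(x)\,J(\tau,x)+O(\varepsilon\|v\|_V),\label{Est:Asym}\\
J(\tau,x)&:=\int_{[0,1]^d}e(\tau|z-z_x|^2)\,dz .\nonumber
\end{align}
Van der Corput's lemma in each coordinate yields $|J|\lesssim\max\{1,|\tau|\}^{-d/2}$. For $q<2H$, the integral of this bound over $\{\tau:q\max\{1,|\tau|\}\geq H\}$ is $O((q/H)^{d/2-1})$. In view of \eqref{Def:Height} and \eqref{Est:Meas}, this proves \eqref{Est:S1}.

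For \eqref{Est:S2}, let $H'\leq H$ be dyadic. Consider the arcs given by $H'\leq q<2H'$, $a\in\Z_q^\times$, and $|\tau|\leq\frac1{6d}$. They are disjoint. On each of them $h_N(t)=q$, since $N^2\|q't\|\geq N^2/q-q>q$ for $q'<q$. On these arcs we also have $\operatorname{Re}J\geq\frac12$. Thus \eqref{Est:Asym} gives, on $Q$,
\[
\sum_{H'\leq q<2H'}\sum_{a\in\Z_q^\times}|G_{a/q}v|\lesssim\sR_{Q,H'}v+H^{-d}\|v\|_V .
\]
By Lemma \ref{L:Single} and the inequality $\gamma<\frac d2-1$,
\[
\ave{Sv}_{Q,s}\lesssim\sum_{H'\leq H}\Big(\frac{H'}H\Big)^{\frac d2-1}(H')^{-\gamma}\|v\|_V\lesssim H^{-\gamma}\|v\|_V .
\]

\emph{Step 4: counting jumps.} By \eqref{Est:S1}, it remains to prove
\begin{equation}\label{Est:Chain}
\Big\|\sup_{Q\in\cG}1_Q\,Sv_Q\Big\|_s\lesssim H^{-\gamma}|Q_0|^{1/s}.
\end{equation}
For each $k\geq0$ we construct $\cF_k\subset\cG$ recursively. It contains $Q_0$. Whenever it contains $R$, it also contains the \emph{successors} of $R$, that is, the maximal cubes $R'\in\cG$ with $R'\subset R$ and $\|v_{R'}-v_R\|_V>2^{2-k}$. Note that $\cF_0=\{Q_0\}$.

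Put $D(R)=\|(f-v_R)1_R\|_2^2$. If $R'$ is a successor of $R$, then by orthogonality
\[
\|(f-v_R)1_{R'}\|_2^2=D(R')+\|(v_{R'}-v_R)1_{R'}\|_2^2\geq D(R')+4^{-k}|R'| .
\]
The successors of $R$ are disjoint, so $D(R)\geq\sum_{R'}(D(R')+4^{-k}|R'|)$. Summing over $R\in\cF_k$ and using $D(Q_0)\leq|Q_0|$, we obtain
\begin{equation}\label{Est:Pack}
\sum_{R\in\cF_k}|R|\leq(1+4^k)|Q_0| .
\end{equation}

For $Q\in\cG$, let $\pi_kQ$ be the smallest member of $\cF_k$ containing $Q$. Then $\|v_Q-v_{\pi_kQ}\|_V\leq2^{2-k}$. Since $\cG$ is finite, we have the finite expansion
\[
v_Q=v_{Q_0}+\sum_{k\geq1}\Delta_kQ,\qquad\Delta_kQ:=v_{\pi_kQ}-v_{\pi_{k-1}Q},\qquad\|\Delta_kQ\|_V\lesssim2^{-k}.
\]
If $R$ is the smaller of the cubes $\pi_kQ$ and $\pi_{k-1}Q$, then $R\supset Q$ and $\Delta_kQ=\Delta_kR$. By \eqref{Est:S2} and \eqref{Est:Pack},
\[
\Big\|\sup_{Q\in\cG}1_Q\,S(\Delta_kQ)\Big\|_s^s\leq\sum_{R\in\cF_k\cup\cF_{k-1}}\|1_R\,S(\Delta_kR)\|_s^s\lesssim H^{-\gamma s}2^{-k(s-2)}|Q_0| .
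\]
Because $s>2$, the $s$-th roots of these bounds are summable in $k$. The term $v_{Q_0}$ is covered by \eqref{Est:S2}. This proves \eqref{Est:Chain} and the theorem.
\end{proof}

\section{Improving Properties at Small Radii}

Let $(\frac1{p_0},\frac1{r_0})=P_{d,3}$, and introduce two further constants:
\begin{align*}
\frac1{p_0}&=\frac{d-2}d, & \frac1{r_0}&=1-\frac{2(d-2)}{d^2},\\
\rho&=\frac8{d(d+2)(d-4)}, & \kappa&=\frac{d-2}{d^2}+\frac\rho2 .
\end{align*}
This section is devoted to the following estimate, which covers the cubes that are too small for \S3 and \S4.

\begin{theorem}\label{Thm:Small}
There are $\sigma_0,\eta_0>0$, depending only on $d$, with the following property. Let $Q$ be a cube of side $N$, and let $\alpha,\beta\in[N^{-d},1]$ satisfy
\begin{equation}\label{Est:Threshold}
N\leq\alpha^{-1/d}\beta^{-\kappa}(\alpha\beta)^{-\sigma_0}.
\end{equation}
Then for all $E,F\subset Q$ with $|E|\leq\alpha|Q|$ and $|F|\leq\beta|Q|$,
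\[
\langle\sM_Q1_E,1_F\rangle\lesssim N^{2-d}(|E|+|F|)+N^{-\eta_0}\alpha^{1/p_0}\beta^{1/r_0}|Q| .
\]
\end{theorem}

We first count lattice points on an intersection of spheres. Bounds of this kind are known; see \cite[\S2]{HY}, where one is quoted from work of Huang and Zhang. We include a short proof.

\begin{lemma}\label{L:Spheres}
Let $1\leq j\leq d-2$, and let $Q$ be a cube of side $N$. Any $j+1$ spheres in $\R^d$ with affinely independent centers have $O(N^{d-2-j+\delta})$ common points in $Q$.
\end{lemma}

\begin{proof}
Subtracting the equations of the spheres confines the common points to an affine subspace of dimension $d-j$. This subspace is parametrized by some $d-j$ of the coordinates. Fixing $d-j-2$ of them leaves a plane, which meets the first sphere in a circle or in at most one point. It therefore suffices to show that every circle contains $O(N^\delta)$ points of $Q$.

We may assume that the circle contains three points of $Q$, and after a translation that these are $0,v,v'$. The nonzero integer vector $w=|v|^2v'-(v\cdot v')v$ is orthogonal to $v$, and $v,w$ span the plane of the circle. The center $z$ satisfies $2z\cdot v=|v|^2$ and $2z\cdot v'=|v'|^2$. Hence $2z\cdot v$ and $2z\cdot w$ are integers of size $O(N^4)$.

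A lattice point $y$ on the circle is determined by the integers $X=2(y-z)\cdot v$ and $Y=2(y-z)\cdot w$. They satisfy
\[
(|w|^2X)^2+|v|^2|w|^2\,Y^2=4|v|^2|w|^4|z|^2=:n .
\]
Taking $y=0$ shows that $n$ is a positive integer of size $O(N^{O(1)})$. Thus $|w|^2X+Y\sqrt{-|v|^2|w|^2}$ is an algebraic integer of norm $n$ in a fixed imaginary quadratic field. Such a field has at most $\nu(n)$ ideals of norm $n$ and at most six units. So there are at most $6\nu(n)\lesssim N^\delta$ points $y$.
\end{proof}

The next lemma is a double counting argument in the manner of K\H{o}v\'ari, S\'os, and Tur\'an \cite{KST}.

\begin{lemma}\label{L:Inc}
Let $Q$ be a cube of side $N$, let $E,F\subset Q$, and let $n:F\to\Z_{\geq0}$. The number $I$ of pairs $(x,y)\in F\times E$ with $|x-y|^2=n(x)$ satisfies
\begin{align}
I&\lesssim|F|+N^{\frac{d-1}2}|E|\,|F|^{\frac12},\label{Est:Inc1}\\
I&\lesssim N^{j-1}|E|+N^{\frac{d-2-j}{j+1}+\delta}|E|^{\frac j{j+1}}|F|\qquad(1\leq j\leq d-2).\label{Est:Inc2}
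\end{align}
\end{lemma}

\begin{proof}
Call the pairs counted by $I$ incident. We use twice that an affine subspace of dimension $i$ contains at most $N^i$ points of $Q$.

Let $k(x)$ be the number of $y\in E$ incident to $x$. If $x$ is incident to two distinct points, it lies on their bisecting hyperplane. So $\sum_xk(x)(k(x)-1)\leq N^{d-1}|E|^2$. The $x$ with $k(x)\leq1$ contribute at most $|F|$ to $I$. The Cauchy--Schwarz inequality, applied to the others, gives \eqref{Est:Inc1}.

Now let $m(y)$ be the number of $x\in F$ incident to $y$. The $y$ with $m(y)<2N^{j-1}$ contribute at most $2N^{j-1}|E|$ to $I$. For any other $y$, choose points $x_0,\dots,x_j$ incident to $y$ one at a time, each outside the affine span of its predecessors. That span has dimension at most $j-1$, so there are at least $m(y)/2$ choices at each step. By Lemma \ref{L:Spheres}, each affinely independent tuple in $F^{j+1}$ arises from $O(N^{d-2-j+\delta})$ points $y$. Hence
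\[
\sum_{y:\,m(y)\geq2N^{j-1}}m(y)^{j+1}\lesssim N^{d-2-j+\delta}|F|^{j+1},
\]
and H\"older's inequality gives \eqref{Est:Inc2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Small}]
The case $N=1$ is trivial, so let $N\geq2$. Choose $n(x)$ attaining the maximum in $\sM_Q1_E(x)$, so that $\langle\sM_Q1_E,1_F\rangle=N^{2-d}I$. Write
\[
\alpha=N^{\varphi-d},\qquad\beta=N^{-\psi},\qquad u=\frac2d\Big(\varphi-\frac{d-2}d\,\psi\Big).
\]
Then $(\varphi,\psi)\in[0,d]^2$, $|E|\leq N^\varphi$, and $|F|\leq N^{d-\psi}$. The definition of $u$ gives
\[
N^{2-d}\,N^{\varphi+d-\psi-u}=\alpha^{1/p_0}\beta^{1/r_0}|Q| .
\]
Taking logarithms in \eqref{Est:Threshold}, we get $\varphi/d\leq\kappa\psi+2d\sigma_0$, that is,
\begin{equation}\label{Est:u}
u\leq\rho\psi+4d\sigma_0 .
\end{equation}

Define continuous functions on $[0,d]^2$ by
\begin{align*}
\mu_1&=u+\frac{d-3-\varphi}2,\\
\mu_j&=u+\max\Big\{\psi+j-1-d,\ \frac{d-2-j-\varphi}{j+1}\Big\}\qquad(2\leq j\leq d-2),\\
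\mu&=\min\Big\{u,\ u+\frac{\psi-1}2,\ \mu_1,\dots,\mu_{d-2}\Big\}.
\end{align*}
The entries of the minimum correspond to the trivial bound $I\leq|E||F|$, to \eqref{Est:Inc1}, and to \eqref{Est:Inc2} for $j=1,\dots,d-2$. Together these bounds say that
\[
I\lesssim|E|+|F|+N^{\varphi+d-\psi-u}\,N^{\mu+\delta}.
\]
We claim that $\mu<0$ on the compact set $\{(\varphi,\psi)\in[0,d]^2:u\leq\rho\psi\}$. Granting this, compactness provides $\sigma_0,\eta_0>0$ such that $\mu\leq-2\eta_0$ whenever \eqref{Est:u} holds. The theorem then follows with $\delta=\eta_0$.

To prove the claim, put $j_0=\frac{(d-2)^2}{2d}$ and $b_j=\frac{d-2}d-\rho(j-j_0)_+$. We first check that
\begin{equation}\label{Est:b}
(d-j)\,b_j>d-2-j\qquad(1\leq j\leq d-2).
\end{equation}
This inequality is equivalent to
\[
4(d-j)(j-j_0)_+<(d+2)(d-4)\,j .
\]
For $d\geq6$ the left side vanishes at $j=1$, while for $j\geq2$ we have $4(d-j)\leq4(d-2)\leq(d+2)(d-4)$ and $(j-j_0)_+<j$. For $d=5$ we have $j_0=\frac9{10}$, and the three cases read $\frac85<7$, $\frac{66}5<14$, and $\frac{84}5<21$. So \eqref{Est:b} holds, and in particular $b_j>0$.

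Now suppose that $u\leq\rho\psi$. If $u<0$ or $\psi=0$, one of the first two entries of $\mu$ is negative. We may therefore assume $\psi>0$ and $0\leq u\leq\rho\psi$. Let $j$ be the least integer in $[1,d-2]$ with $\psi+u\geq d-j$, and let $j=d-2$ if there is no such integer. If $j\geq2$, then $u+\psi+j-1-d<0$. To obtain $\mu_j<0$, it thus suffices to show that $\varphi-(j+1)u>d-2-j$. Since $\varphi=\frac d2u+\frac{d-2}d\psi$ and $u\leq\rho(\psi+u)$,
\[
\varphi-(j+1)u=\frac{d-2}d(\psi+u)-(j-j_0)u\geq(\psi+u)\,b_j .
\]
If $\psi+u\geq d-j$, the right side exceeds $d-2-j$ by \eqref{Est:b}. Otherwise $j=d-2$, and the right side is positive, which is again what is needed.
\end{proof}

\section{Sharp Improving Properties for $\sup_{\Lambda\leq\lambda<2\Lambda}|\sA_\lambda|$}

We now combine the preceding sections into one local estimate, from which both parts of Theorem \ref{Thm:Main} will follow.

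\begin{theorem}\label{Thm:Local}
Let $(\frac1p,\frac1r)\in\cP(d)$ with $p<\infty$, and let $\cG$ be a tree with top $Q_0$. Suppose that $f,g\geq0$ satisfy $\ave{f}_{Q,p}\leq1$ and $\ave{g}_{Q,r}\leq1$ for all $Q\in\cG$. Then
\[
\Big\langle\sup_{Q\in\cG}\sM_Qf,\,g\Big\rangle\lesssim|Q_0| .
\]
\end{theorem}

For each $x\in Q_0$, fix a cube $Q(x)\in\cG$ containing $x$, and put $\sL f(x)=\sM_{Q(x)}f(x)$. It suffices to bound $\langle\sL f,g\rangle$ uniformly in this choice. For $E,F\subset Q_0$, set
\[
Z(E,F)=\sum_{x\in F:\,E\cap Q(x)\neq\emptyset}\ell(Q(x))^{2-d}.
\]
We treat indicator functions at the vertex $P_{d,3}$ first.

\begin{prop}\label{Prop:Restr}
There is $\eta=\eta(d)>0$ with the following property. Let $\alpha,\beta\in(0,1]$, and let $E,F\subset Q_0$ satisfy $|E\cap Q|\leq\alpha|Q|$ and $|F\cap Q|\leq\beta|Q|$ for all $Q\in\cG$. Then
\[
\langle\sL1_E,1_F\rangle\lesssim(\alpha\beta)^\eta\alpha^{1/p_0}\beta^{1/r_0}|Q_0|+\beta^{\frac{d-2}d}|E|+Z(E,F).
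\]
\end{prop}

\begin{proof}
For $d\geq5$ we have $4d<(d-2)(d+2)(d-4)$, which says that $1-\kappa>1/r_0$. Direct computation also gives
\begin{equation}\label{Est:Exp}
\frac{d-4}{2d}+\frac12=\frac1{p_0},\qquad\frac{d-4}2\,\kappa+1-\frac d{2(d+2)}=\frac1{r_0}.
\end{equation}
Fix $\sigma\in(0,\sigma_0]$ so small that $1-\frac1d-\sigma>\frac1{p_0}$ and $1-\kappa-\sigma>\frac1{r_0}$. Define $H\in2^\N$ by
\[
H\leq\alpha^{-1/d}\beta^{-\kappa}(\alpha\beta)^{-\sigma}<2H .
\]
In particular $H\leq(\alpha\beta)^{-1}$.

Consider first the points $x\in F$ with $\ell(Q(x))\geq2H$. By Lemma \ref{L:Dec} and Proposition \ref{Prop:C},
\[
\sL1_E(x)\lesssim H^{1+\delta}\alpha^{1-\delta}+\sum_{H'\geq H}\sup_{Q\in\cG}\sR_{Q,H'}1_E(x).
\]
Apply Theorem \ref{Thm:Res} to $\alpha^{-1/2}1_E$, and use H\"older's inequality with $|F|\leq\beta|Q_0|$. These points contribute at most a constant times
\[
\big(H^{1+\delta}\alpha^{1-\delta}\beta+H^{-\gamma}\log(2H)\,\alpha^{1/2}\beta^{1-1/s}\big)|Q_0| .
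\]
As $s$ decreases to $\frac{2(d+2)}d$, the exponent $\gamma$ increases to $\frac d2-2$. So, for every $\delta>0$, the contribution is at most a constant times
\[
(\alpha\beta)^{-\delta}\Big(H\alpha\beta+H^{2-\frac d2}\alpha^{\frac12}\beta^{1-\frac d{2(d+2)}}\Big)|Q_0| .
\]
By the choice of $H$ and \eqref{Est:Exp},
\begin{align*}
H\alpha\beta&\leq\alpha^{1-\frac1d-\sigma}\beta^{1-\kappa-\sigma},\\
H^{2-\frac d2}\alpha^{\frac12}\beta^{1-\frac d{2(d+2)}}&\simeq(\alpha\beta)^{\frac{(d-4)\sigma}2}\alpha^{1/p_0}\beta^{1/r_0}.
\end{align*}
Both are smaller than $\alpha^{1/p_0}\beta^{1/r_0}$ by a fixed power of $\alpha\beta$. A small choice of $\delta$ therefore gives an acceptable bound.

The other points of $F$ lie in the disjoint sets $F_Q=\{x\in F:Q(x)=Q\}$, where $Q\in\cG$ and $N=\ell(Q)\leq H$. Only cubes for which both $E\cap Q$ and $F_Q$ are nonempty contribute. For those cubes $\alpha,\beta\geq N^{-d}$, and \eqref{Est:Threshold} holds. Theorem \ref{Thm:Small} gives
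\[
\langle\sM_Q1_E,1_{F_Q}\rangle\lesssim N^{2-d}|E\cap Q|+N^{2-d}|F_Q|+N^{-\eta_0}\alpha^{1/p_0}\beta^{1/r_0}|Q| .
\]
Sum over these cubes, recalling that cubes of equal side are disjoint. Since $N\geq\beta^{-1/d}$, the first terms add up to $O(\beta^{(d-2)/d}|E|)$. The second terms add up to at most $Z(E,F)$. Since $N\geq(\alpha\beta)^{-1/(2d)}$, the third terms add up to $O((\alpha\beta)^{\eta_0/(2d)}\alpha^{1/p_0}\beta^{1/r_0}|Q_0|)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Local}]
Decreasing $r$ weakens the hypothesis on $g$. We may therefore assume that
\[
p_0\leq p<\infty,\qquad\frac1r=1-\frac2{dp}.
\]
With $\theta=p_0/p$, we then have $\frac1r=\frac\theta{r_0}+1-\theta$. We shall also use the identity
\begin{equation}\label{Est:Id}
1-\frac{d-2}d\,r=(p-1)(r-1)>0,
\end{equation}
which follows from $p(r-1)=2r/d$.

Besides Proposition \ref{Prop:Restr}, there is the trivial bound $\langle\sL1_E,1_F\rangle\lesssim|F|\leq\beta|Q_0|$. Replace each of the first two terms of the proposition by its minimum with $|F|$, and bound the first minimum by a geometric mean. This gives
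\begin{equation}\label{Est:Restr}
\begin{split}
\langle\sL1_E,1_F\rangle\lesssim{}&(\alpha\beta)^{\theta\eta}\alpha^{1/p}\beta^{1/r}|Q_0|\\
&+\min\big\{\beta^{\frac{d-2}d}|E|,|F|\big\}+Z(E,F).
\end{split}
\end{equation}

Let $E_0=\{x\in Q_0:f(x)<2\}$ and $E_i=\{x\in Q_0:2^i\leq f(x)<2^{i+1}\}$ for $i\geq1$. Define $F_j$ from $g$ in the same way. Then
\begin{equation}\label{Est:Levels}
\sum_i2^{ip}|E_i|+\sum_j2^{jr}|F_j|\lesssim|Q_0|,
\end{equation}
and $\langle\sL f,g\rangle\leq4\sum_{i,j\geq0}2^{i+j}\langle\sL1_{E_i},1_{F_j}\rangle$. By Chebyshev's inequality, \eqref{Est:Restr} applies to $E_i,F_j$ with $\alpha=2^{-ip}$ and $\beta=2^{-jr}$. We sum its three terms in turn.

The first terms contribute $\sum_{i,j}2^{-\theta\eta(ip+jr)}|Q_0|\lesssim|Q_0|$.

For the second terms, use the bound $|F_j|$ when $i\leq j(r-1)$ and the other bound when $i>j(r-1)$. By \eqref{Est:Id} and \eqref{Est:Levels}, they contribute at most
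\begin{align*}
&\sum_j2^j|F_j|\sum_{i\leq j(r-1)}2^i+\sum_i2^i|E_i|\sum_{j<i/(r-1)}2^{j(p-1)(r-1)}\\
&\qquad\lesssim\sum_j2^{jr}|F_j|+\sum_i2^{ip}|E_i|\lesssim|Q_0| .
\end{align*}

For the third terms, note that if $E_i$ meets $Q(x)$, then $2^{ip}\leq|Q(x)|$. Since $p\geq p_0$, this gives $2^i\leq\ell(Q(x))^{d-2}$. Hence $\sum_i2^iZ(E_i,F_j)\leq2|F_j|$, and these terms contribute $O(\sum_j2^j|F_j|)=O(|Q_0|)$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{Thm:Main}]
Let $(\frac1p,\frac1r)\in\cP(d)$. The case $p=\infty$ is the trivial $\ell^\infty$ bound. For $p<\infty$, Theorem \ref{Thm:Local} with $\cG=\{Q\}$ and duality give
\[
\|\sM_Qf\|_{r'}\lesssim|Q|^{1/r'-1/p}\|f1_Q\|_p .
\]
Since $p\leq r'$, we may sum over the disjoint cubes in \eqref{Est:Loc}, and \eqref{Est:Imp} follows.

For the converse, indicators of arbitrarily large cubes show that $p\leq r'$ is necessary. Next we test on three standard examples; compare \cite{Kesler1}.
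\begin{itemize}
\item If $f$ is the indicator of $\{|y|\leq3\Lambda\}$, the maximal function equals $1$ on $\{|x|\leq\Lambda\}$.
\item If $f=1_{\{0\}}$, the maximal function is $\simeq\Lambda^{2-d}$ on $\{\Lambda\leq|x|<2\Lambda\}$.
\item If $f$ is the indicator of $\{|y|=\Lambda\}$, the maximal function equals $1$ at the origin.
\end{itemize}
With \eqref{Est:Count}, these give
\begin{equation}\label{Est:Lower}
\Big\|\sup_{\Lambda\leq\lambda<2\Lambda}|\sA_\lambda|\Big\|_{\ell^p\to\ell^{r'}}\gtrsim\Lambda^{\frac d{r'}-\frac dp}+\Lambda^{2-d+\frac d{r'}}+\Lambda^{-\frac{d-2}p}.
\end{equation}
Comparing the last two terms with \eqref{Est:Imp} as $\Lambda\to\infty$ yields \eqref{Def:P}.
\end{proof}

\begin{corollary}\label{Cor:Norm}
For $d\geq5$, $1\leq p\leq r'\leq\infty$, and $\Lambda\in2^\N$, the two sides of \eqref{Est:Lower} are comparable.
\end{corollary}

\begin{proof}
The region $\frac1p+\frac1r\geq1$ is the union of three convex polygons: the triangle $\cP(d)$, the quadrilateral with vertices $P_{d,2},(1,0),(1,1),P_{d,3}$, and the triangle with vertices $P_{d,1},P_{d,3},(1,1)$. The maximal function is at most a constant times $\Lambda^{2-d}\,|f|*1_{\{|y|<2\Lambda\}}$. So its norm is $O(\Lambda^2)$ at $(1,0)$ and $O(\Lambda^{2-d})$ at $(1,1)$. Together with \eqref{Est:Imp}, this shows that the first, second, and third terms in \eqref{Est:Lower} bound the norm at all vertices of the first, second, and third polygon, respectively. Linearize the supremum and apply the Riesz--Thorin theorem.
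\end{proof}

\section{Sharp Sparse Bounds for $\sup_\lambda|\sA_\lambda|$}

It remains to prove the statement about \eqref{Est:Sp}. We use the stopping time recursion of \cite{Lacey,KLM}. Since Theorem \ref{Thm:Local} applies to general functions, no exponent is lost.

\begin{proof}[Proof of the second part of Theorem \ref{Thm:Main}]
Let $(\frac1p,\frac1r)\in\cP(d)$ with $\frac1p+\frac1r>1$. We may assume that $f,g\geq0$. For $Q_0\in\mathcal{D}^\omega$, put
\[
\mathscr{B}(Q_0)=\Big\langle\sup_{Q\in\mathcal{D}^\omega:\,Q\subset Q_0}\sM_Qf,\,g\Big\rangle .
\]
Since $f$ and $g$ are finitely supported, only finitely many radii contribute to $\langle\sup_\lambda\sA_\lambda f,g\rangle$. By \eqref{Est:Loc}, there is $N_0\in2^\N$ such that
\[
\Big\langle\sup_\lambda\sA_\lambda f,g\Big\rangle\lesssim\sum_\omega\ \sum_{Q_0\in\mathcal{D}^\omega:\,\ell(Q_0)=N_0}\mathscr{B}(Q_0).
\]
It suffices to dominate the inner sum by a sparse form for each $\omega$.

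If $f$ or $g$ vanishes on $Q_0$, then $\mathscr{B}(Q_0)=0$. Otherwise let $\mathcal{Q}(Q_0)$ consist of the maximal dyadic cubes $Q\subset Q_0$ for which
\[
\ave{f}_{Q,p}^p>5\ave{f}_{Q_0,p}^p\qquad\text{or}\qquad\ave{g}_{Q,r}^r>5\ave{g}_{Q_0,r}^r .
\]
Their union has at most $\frac25|Q_0|$ points. The dyadic subcubes of $Q_0$ that are contained in no member of $\mathcal{Q}(Q_0)$ form a tree. Applying Theorem \ref{Thm:Local} on this tree to suitable multiples of $f$ and $g$, we get
\[
\mathscr{B}(Q_0)\leq A\ave{f}_{Q_0,p}\ave{g}_{Q_0,r}|Q_0|+\sum_{Q\in\mathcal{Q}(Q_0)}\mathscr{B}(Q).
\]
Iterate this inequality. The process stops because the side lengths decrease. The cubes that occur form a sparse collection, with $E_Q=Q\setminus\bigcup_{Q'\in\mathcal{Q}(Q)}Q'$. This proves \eqref{Est:Sp}.

Conversely, suppose that $\frac1p+\frac1r>1$ and that \eqref{Est:Sp} holds. Take
\[
(f,g)=\big(1_{\{0\}},1_{\{\Lambda\leq|x|<2\Lambda\}}\big)\qquad\text{or}\qquad(f,g)=\big(1_{\{|x|=\Lambda\}},1_{\{0\}}\big).
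\]
In both cases, a cube contributing to $\Lambda_{\cS,p,r}(f,g)$ contains the origin and has side $\gtrsim\Lambda$. A sparse collection has $O(1)$ cubes through the origin in each dyadic range of side lengths. Hence
\[
\Lambda_{\cS,p,r}(f,g)\lesssim\Lambda^{d(1-\frac1p-\frac1r)}\|f\|_p\|g\|_r .
\]
The first pair gives $\Lambda^2\lesssim\Lambda^{d-d/p}$, and the second gives $1\lesssim\Lambda^{d-d/r-2/p}$. Letting $\Lambda\to\infty$, we obtain \eqref{Def:P}.
\end{proof}

Sparse bounds are known to imply weak type estimates; see \cite{CCDO}. We give the short argument in our case.

\begin{corollary}\label{Cor:Weak}
Let $d\geq5$ and $p=\frac d{d-2}$. For all $f\in\ell^p(\Z^d)$ and $z>0$,
\[
\Big|\Big\{x:\sup_\lambda|\sA_\lambda f(x)|>z\Big\}\Big|\lesssim z^{-p}\|f\|_p^p .
\]
\end{corollary}

\begin{proof}
By monotone convergence we may assume that $f\geq0$ is finitely supported. The level set $F$ in question is then finite, and we may assume it is nonempty. Let $r=r_0$ and fix $t$ with $p<t<r'$. Write $\mathsf{M}_pf(x)=\sup_{Q\ni x}\ave{f}_{Q,p}$; this operator is of weak type $(p,p)$.

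Put $b=A\|f\|_p|F|^{-1/p}$, with $A=A(d)$ so large that $\Omega=\{\mathsf{M}_pf>b\}$ has at most $|F|/2$ points. Let $g=1_{F\setminus\Omega}$. Every cube that meets the support of $g$ has $\ave{f}_{Q,p}\leq b$. For any sparse $\cS$, therefore,
\[
\Lambda_{\cS,p,r}(f,g)\leq2\sum_x\min\{\mathsf{M}_pf(x),b\}\,\mathsf{M}_rg(x)\leq2\|\min\{\mathsf{M}_pf,b\}\|_t\,\|\mathsf{M}_rg\|_{t'} .
\]
Since $t>p$, the first norm is $O(b^{1-p/t}\|f\|_p^{p/t})=O(b|F|^{1/t})$. Since $t'>r$, the second is $O(|F|^{1/t'})$. Now \eqref{Est:Sp} at $P_{d,3}$ gives $z|F|\lesssim b|F|$, which is the desired estimate.
\end{proof}

\end{document}
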